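\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}

\title{Longest increasing subsequences of heavy-tailed random walks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
For a random walk attracted to a two-sided strictly stable law, we prove that the longest increasing subsequence of the first $n$ positions has length $n^{\beta+o(1)}$, where $\beta$ depends only on the limit law. The exponent exceeds the positivity parameter exactly when the limit process has positive jumps. In particular $\beta>1/2$ for every symmetric stable law of index $\alpha<2$. For arbitrary symmetric walks we give a necessary and sufficient condition for the exponent to be $1/2$.
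\end{abstract}
\maketitle

\section{Introduction and preliminaries}

The longest increasing subsequence of $n$ independent samples from a continuous law has length of order $\sqrt n$, whatever the law. For the positions of a random walk the answer depends on the steps, and little is known when their variance is infinite. We study this case by means of the renewal functions $V$ and $\widehat V$ of the ladder heights.

Let $S_0=0$ and $S_n=\xi_1+\dots+\xi_n$, where the steps are independent copies of a non-constant real variable $\xi$. Let $L_n$ and $\bar L_n$ be the maximal lengths of a strictly increasing and of a non-decreasing subsequence of $S_1,\dots,S_n$. Let $Z$ be a strictly stable process of index $\alpha\in(0,2]$ with $\rho=\P(Z_1>0)\in(0,1)$. We write $S\in\D(\alpha,\rho)$ if $S_n/a_n$ converges in law to $Z_1$ for some $a_n>0$. Our main result (Theorem \ref{thm:main}) provides a number $\beta=\beta(\alpha,\rho)$ such that, for every such walk, almost surely
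$$L_n=n^{\beta+o(1)}\quad\text{and}\quad \bar L_n=n^{\beta+o(1)}.$$
If $Z$ has no positive jumps, then $\beta=\rho$. Otherwise
$$\rho<\beta\le 1/\alpha\quad\text{and}\quad\beta<1,$$
the last inequality being Proposition \ref{prop:upper}. Theorem \ref{thm:sym} determines all symmetric walks for which $L_n=n^{1/2+o(1)}$.

The ladder points form an increasing subsequence of length about $n^\rho$, and the difficulty is to beat it by a power. We use the method applied by Grzywny \cite{Gr} to exit times of non-symmetric L\'evy processes. The mean exit time from an interval is bounded above by the product $V\widehat V$ \cite[Proposition 4]{Gr}. Vigon's equation \cite{Vi} bounds the tail of the ladder height below by $\widehat V$ times the tail of a jump \cite[proof of Lemma 1]{Gr}. For random walks we combine these two bounds to eliminate $\widehat V$, and find that a ladder step of size $x$ has probability at least of order $1/V(x)$. Such a step leaves a gap in the record values, and the walk can later run through a longer sequence of ladder points inside that gap. This gains a fixed factor at every scale (Proposition \ref{prop:gain}).

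Angel, Balka and Peres \cite{ABP} proved that $\bar L_n=n^{1/2+o(1)}$ for centred steps of finite variance. Pemantle and Peres \cite{PP} showed that this is not universal among symmetric walks. For their ultra-fat tailed walk they obtained the bounds $n^{0.690}$ and $n^{0.815}$, and they obtained a lower bound with exponent above $1/2$ for symmetric stable steps when $\alpha$ is sufficiently small. Simulations by Mendon\c{c}a \cite{Me} indicate non-trivial exponents for other heavy-tailed laws. To our knowledge it has remained open whether the exponent exceeds $1/2$ for all $\alpha<2$, and whether it exists. We answer both questions. We do not find the value of $\beta$ when $Z$ has positive jumps. From \cite{ABP} we borrow the submultiplicative tail bound in Lemma \ref{lem:conc} and the idea of counting visits to horizontal strips at two scales.

For $x>0$ put
$$h(x)=\E\left[1\wedge\frac{\xi^2}{x^2}\right],\qquad \sigma_x=\min\{n:|S_n|>x\}.$$
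The function $h$ is continuous and non-increasing, and $x^2h(x)$ is non-decreasing. By Pruitt \cite{Pr} there is an absolute constant $C_1$ such that for symmetric walks
\begin{equation}\label{eq:pruitt}
\P(\sigma_x\le n)\le C_1nh(x),\qquad \frac1{4C_1h(x)}\le\E\sigma_x\le\frac{C_1}{h(x)}.
\end{equation}

We use the following standard facts \cite{Be,Fe}. One has $1-1/\alpha\le\rho\le1/\alpha$, and $Z$ has positive jumps if and only if $\alpha\rho<1$. The law of $Z_1$ has a bounded density and support $\R$, and $\P(\sup_{t\le1}|Z_t|>y)\le Cy^{-\alpha}$. If $S\in\D(\alpha,\rho)$, then $a_n$ is regularly varying of index $1/\alpha$ and
\begin{equation}\label{eq:tails}
n\P(\pm\xi>ya_n)\to c_\pm y^{-\alpha},\quad y>0,
\end{equation}
with $c_+>0$ when $\alpha\rho<1$. By Skorokhod's theorem \cite[Theorem 16.14]{Ka}, if $S_k/a_k$ converges in law to $Z_1$ along a sequence of integers $k$, then $(S_{\lfloor kt\rfloor}/a_k)_{t\ge0}$ converges to $Z$ in the Skorokhod topology along that sequence.

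The letters $c,C$ stand for positive constants that may change between occurrences. Unless called absolute, they may depend on the laws of $\xi$ and $Z$ and on parameters fixed in a proof. We write $f\approx g$ if $cg\le f\le Cg$.

\section{Fluctuation theory}

In this section we assume that $\P(S_n>0)\to\rho\in(0,1)$. This covers $\D(\alpha,\rho)$ and, with $\rho=1/2$, all symmetric walks. Let $T_0=0$, let $T_k$ be the strict ascending ladder epochs, and let $H_k=S_{T_k}$. The $T_k$ are finite, and $\P(T_1>n)$ is regularly varying of index $-\rho$ \cite[Theorem 8.9.12]{BGT}. For symmetric walks $\P(T_1>n)\approx n^{-1/2}$ \cite[XII.7]{Fe}. The \emph{excursions}
$$e_k=(S_{T_{k-1}+t}-H_{k-1})_{0\le t\le T_k-T_{k-1}},\quad k\ge1,$$
are independent and identically distributed. Define
$$V(x)=\sum_{k\ge0}\P(H_k\le x),\qquad \widehat V(x)=\E\,\#\{0\le t<T_1:S_t\ge-x\}.$$
The function $V$ is finite, unbounded and subadditive. By duality, $\widehat V$ is the renewal function of the weak descending ladder heights. For symmetric walks it is a constant multiple of $V$ \cite[XII.1--2]{Fe}.

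We start with a random walk version of the bounds in \cite{Gr}. For symmetric L\'evy processes the second claim goes back to \cite{KMR}.

\begin{lemma}\label{lem:product}
For $x>0$ we have $\E\sigma_x\le V(x)\widehat V(2x)$. If $S$ is symmetric, then $V(x)\approx h(x)^{-1/2}$.
\end{lemma}
\begin{proof}
Each time $t<\sigma_x$ lies in an interval $[T_k,T_{k+1})$ with $H_k\le x$ and $S_t-H_k\ge-2x$. Since $e_{k+1}$ is independent of $H_k$, summation over $k$ proves the first claim. For symmetric walks it gives $V(x)^2\ge c/h(x)$, by \eqref{eq:pruitt} and subadditivity.

For the opposite bound take $n=\lceil4\E\sigma_x\rceil$. By symmetry and Markov's inequality, $\P(\max_{t\le n}S_t>x)\ge1/4$. With $a=\lceil C\sqrt n\rceil$ and $C$ large,
$$\P(T_a\le n)\le(1-cn^{-1/2})^a\le1/8.$$
Hence $\P(H_a>x)\ge1/8$ and $\P(H_{ja}\le x)\le(7/8)^j$. Thus $V(x)\le8a\le Ch(x)^{-1/2}$.
\end{proof}

We call a level $x>0$ \emph{$\eps$-good} if there is $d\ge4x$ such that
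\begin{equation}\label{eq:good}
\P(-d\le S_{\sigma_x}<-x)\ge\eps\quad\text{and}\quad \E\sigma_x\cdot\P(\xi\ge d-x)\ge\eps.
\end{equation}

\begin{lemma}\label{lem:good}
{\rm(a)} If $S\in\D(\alpha,\rho)$ and $\alpha\rho<1$, then for some $\eps>0$ all large $x$ are $\eps$-good.

{\rm(b)} If $S$ is symmetric and $\P(|\xi|\ge3x)\ge\delta h(x)$, then $x$ is $\eps$-good with $\eps=\min\{1/4,\delta/(8C_1)\}$.
\end{lemma}
\begin{proof}
Considering the last step before the exit, we get for $d>x$
\begin{equation}\label{eq:over}
\P(S_{\sigma_x}<-d)\le\E\sigma_x\cdot\P(\xi<-(d-x)).
\end{equation}

(a) Choose $n=n(x)$ with $a_n/x\to1$. For large $x$ we have $\P(|S_n|>2x)\ge c$, so $\P(\sigma_x>jn)\le(1-c)^j$. Also $\P(\sigma_x>\delta n)\ge1/2$ for a small fixed $\delta$, by Skorokhod's theorem. Hence $\E\sigma_x\approx n$.

For large $B$ the event $\{\sup_{t\le1}Z_t<B,\ Z_1<-1/B\}$ has positive probability. Rescaling it and repeating it finitely many times, we find $s$ with $\P(\sup_{t\le s}Z_t<1/2,\ Z_s<-2)>0$. Therefore $\P(S_{\sigma_x}<-x)\ge c$ for large $x$. By \eqref{eq:over} and \eqref{eq:tails}, the first inequality in \eqref{eq:good} holds with $d=Ax$ for a large fixed $A$. Since $c_+>0$, so does the second, after decreasing $\eps$.

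(b) Let $u=\inf\{v\ge0:\E\sigma_x\,\P(\xi>v)\le1/4\}$ and $d=x+\max\{3x,u\}$. Since $\P(S_{\sigma_x}<-x)=1/2$, \eqref{eq:over} gives the first inequality. If $u>3x$, then $\E\sigma_x\,\P(\xi\ge u)\ge1/4$. Otherwise the second inequality follows from the assumption and \eqref{eq:pruitt}.
\end{proof}

Let $G_N$ be the maximal length of a strictly increasing subsequence of $S_1,\dots,S_{T_N}$ with positive terms. Then $N\le G_N\le L_{T_N}$. All these terms are at most $H_N$, so concatenation gives
\begin{equation}\label{eq:super}
G_{N+N'}\ge G_N+G'_{N'},
\end{equation}
where $G'$ is computed from the independent walk $S_{T_N+\cdot}-H_N$. The next lemma fits $4N$ ladder steps of a shifted walk inside $N$ ladder steps of the original one.

\begin{lemma}\label{lem:nest}
Let $x$ be $\eps$-good, and let $N\ge6$ satisfy $V(x)/32\le N\le V(x)/8$. With $p=(1-e^{-\eps/384})^6$ we have
$$\P(G_N\ge y)\ge p\left(\P(G_{4N}\ge y)-\tfrac78\right),\quad y>0.$$
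\end{lemma}
\begin{proof}
Take $d$ from \eqref{eq:good}. Call an excursion \emph{high} if its last value is at least $d/4$, and \emph{deep} if it visits $[-d-x,-x)$.

If $t<T_1$, $S_t\ge-2x$ and $\xi_{t+1}\ge d-x$, then $T_1=t+1$ and $H_1\ge d-3x\ge d/4$. Summing over $t$, which is the discrete form of Vigon's equation, and using Lemma \ref{lem:product}, we get
$$\P(e_1\text{ is high})\ge\widehat V(2x)\P(\xi\ge d-x)\ge\frac{\E\sigma_x\cdot\P(\xi\ge d-x)}{V(x)}\ge\frac{\eps}{V(x)}.$$
If $-d\le S_{\sigma_x}<-x$, then $e_{k+1}$ is deep for some $k$ with $H_k\le x$. Hence also $\P(e_1\text{ is deep})\ge\eps/V(x)$.

Form six consecutive groups of $\lfloor N/6\rfloor\ge V(x)/384$ excursions, starting with $e_1$. Let $\tau$ be the first time during the sixth group at which the current excursion lies in $[-d-x,-x)$, with $\tau=\infty$ if there is none. Let $F$ be the event that $\tau<\infty$ and each of the first five groups contains a high excursion. Then $\P(F)\ge p$, and $F$ is determined at the stopping time $\tau$. On $F$ the maximum of the walk at time $\tau$ is at least $5d/4\ge d+x$. Thus
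$$0\le S_\tau<\max_{t\le\tau}S_t-x.$$

Let primes refer to the walk $S_{\tau+\cdot}-S_\tau$. If $F$ occurs and $H'_{4N}\le x$, then $S$ reaches no new maximum between $\tau$ and $\tau+T'_{4N}$. So $\tau+T'_{4N}<T_N$, and $G_N\ge G'_{4N}$ because $S_\tau\ge0$. By the strong Markov property,
$$\P(G_N\ge y)\ge p\,\P(G_{4N}\ge y,\ H_{4N}\le x).$$
Finally, $\nu=\#\{k\ge0:H_k\le x\}$ satisfies $\E\nu=V(x)$ and $\E\nu^2\le2V(x)^2$. The Paley--Zygmund inequality yields $\P(H_{4N}\le x)\ge\P(\nu>V(x)/2)\ge1/8$.
\end{proof}

\begin{proposition}\label{prop:gain}
For every $\eps>0$ there are $A>1$ and $\eta>0$ with the following property. Let $x_1,\dots,x_J$ be $\eps$-good levels such that
\begin{equation}\label{eq:spaced}
V(x_1)\ge A,\qquad V(x_{j+1})\ge AV(x_j),\quad 1\le j<J.
\end{equation}
Then $\P(G_N\ge e^{\eta J}N/2)\ge1/5$ for some integer $N\in[V(x_J)/32,V(x_J)/8]$.
\end{proposition}
\begin{proof}
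Let $p$ be as in Lemma \ref{lem:nest}, and put $A=32\cdot512/p^2$ and $e^\eta=1+p/16$. Starting from $N_0=1$, choose $N_j\in[V(x_j)/32,V(x_j)/8]$ to be a multiple of $N_{j-1}$. This is possible by \eqref{eq:spaced}, and $N_j/N_{j-1}\ge512/p^2$. With $g_j=e^{\eta j}N_j$ we prove by induction that
\begin{equation}\label{eq:ind}
\E[G_{N_j}\wedge3g_j]\ge g_j.
\end{equation}
For $j=0$ this is clear. Assume it for $j-1$, and write $g=g_{j-1}$ and $K=N_j/N_{j-1}$.

Split the excursions into consecutive groups of $N_{j-1}$. Let $Y_i$ be the copy of $G_{N_{j-1}}\wedge3g$ given by the $i$th group, multiplied by the constant in $(0,1]$ that makes its mean equal to $g$. The $Y_i$ are independent, lie in $[0,3g]$, and have variance at most $2g^2$. By \eqref{eq:super} and Chebyshev's inequality,
$$\P(G_{4N_j}<3Kg)\le\P(Y_1+\dots+Y_{4K}<3Kg)\le 8/K\le1/16.$$
By Lemma \ref{lem:nest}, the event $F=\{G_{N_j}\ge3Kg\}$ has probability at least $p/16$.

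The sum $\Sigma=Y_1+\dots+Y_K$ does not exceed $G_{N_j}\wedge3Kg$. Therefore
\begin{align*}
\E[G_{N_j}\wedge3Kg]&\ge\E\Sigma+\E[3Kg-\Sigma;F]\ge Kg+2Kg\,\P(F)-\E|\Sigma-Kg|\\
&\ge Kg\left(1+p/8-\sqrt{2/K}\right)\ge Kg(1+p/16)=g_j.
\end{align*}
As $g_j\ge Kg$, this proves \eqref{eq:ind}. For $j=J$ it gives $g_J\le g_J/2+(5g_J/2)\P(G_{N_J}\ge g_J/2)$, which is the claim.
\end{proof}

\begin{corollary}\label{cor:lower}
We have $\liminf_n\log\E L_n/\log n\ge\rho$. Suppose that for some $\eps,c>0$ there are arbitrarily long sequences as in Proposition \ref{prop:gain} with $J\ge c\log V(x_J)$. Then $\limsup_n\log\E L_n/\log n>\rho$.
\end{corollary}
\begin{proof}
For $0<r<\rho$ we have $\E T_N^r\le N\E T_1^r<\infty$. So for $\delta>0$ and $n=\lceil N^{1/\rho+\delta}\rceil$ we have $T_N\le n$, and hence $L_n\ge G_N\ge N$, with probability tending to one. This gives the first claim. Under the second assumption, Proposition \ref{prop:gain} gives $\E L_n\ge N^{1+c\eta}/20$ for arbitrarily large $N$. It remains to take $\delta$ small.
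\end{proof}

\section{Main results}

We first construct the exponent from the stable process. Then we transfer it to random walks, and finally we treat symmetric walks outside the domains of attraction.

For non-empty compact sets $R_1,\dots,R_K\subset\R$ we define two counts.
\begin{itemize}
\item $M^+$ is the largest $m$ for which there are $i_1<\dots<i_m$ and $z_j\in R_{i_j}$ with $z_1\le\dots\le z_m$.
\item $M^-$ is the largest $m$ for which there are $i_1<\dots<i_m$ with $\max R_{i_j}<\min R_{i_{j+1}}$ for all $j<m$.
\end{itemize}
Both lie between $1$ and $K$ and are unchanged by a common increasing affine map. We write $M^\pm_{K,k}$ when $R_i=\{S_t:(i-1)k<t\le ik\}$. We write $M^\pm_K$ when $R_i$ is the closure of $\{Z_t:i-1<t<i\}$, and put $\mu^\pm(K)=\E M_K^\pm$.

\begin{lemma}\label{lem:conc}
Let $\Lambda_n$ be one of $L_n$, $\bar L_n$, $M_n^+$, and let $\lambda(n)=\E\Lambda_n$. Then $\lambda$ is non-decreasing and subadditive. With absolute constants, for integers $j,n\ge1$,
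$$\P(\Lambda_n\ge3j\lambda(n))\le2^{-j},\qquad \E\Lambda_n^2\le C\lambda(n)^2,\qquad \P\left(\Lambda_n<\frac{\lambda(n)}{4j}\right)\le e^{-cj}.$$
In particular, $(\log\Lambda_n-\log\lambda(n))/\log n\to0$ almost surely.
\end{lemma}
\begin{proof}
We have $\max\{\Lambda_m,\Lambda'_n\}\le\Lambda_{m+n}\le\Lambda_m+\Lambda'_n$, where $\Lambda'$ is computed from the increments after time $m$. Also $\Lambda_1=1$. Stopping when $\Lambda$ first equals $a$ gives $\P(\Lambda_n\ge a+b)\le\P(\Lambda_n\ge a)\P(\Lambda_n\ge b)$ for integers $a,b\ge1$. With $a=\lceil2\lambda(n)\rceil\le3\lambda(n)$ we obtain the first bound, and the second follows.

By the Paley--Zygmund inequality, $\P(\Lambda_m\ge\lambda(m)/2)\ge c$. For $j\le n$ put $m=\lfloor n/j\rfloor$. Then $\lambda(m)\ge\lambda(n)/(2j)$, and $\Lambda_n$ dominates $j$ independent copies of $\Lambda_m$. This proves the third bound, which is trivial for $j>n$. The last claim follows from the Borel--Cantelli lemma with $j=\lceil C\log n\rceil$.
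\end{proof}

\begin{lemma}\label{lem:blocks}
There is an absolute constant $C_2$ such that for $K\ge2$ and $k\ge1$
\begin{align}
\E\bar L_{Kk}&\le C_2\log K\cdot\E M^+_{K,k}\cdot\E\bar L_k,\label{eq:up}\\
\E L_{Kk}&\ge(C_2\log K)^{-1}\,\E M^-_{K,k}\cdot\E L_k,\label{eq:down}\\
\mu^+(Kk)&\le C_2\log K\cdot\mu^+(K)\,\mu^+(k).\label{eq:mu}
\end{align}
If $S_k/a_k$ converges in law to $Z_1$ along a sequence of integers $k$, then along it
\begin{equation}\label{eq:semi}
\limsup_k\E M^+_{K,k}\le\mu^+(K),\qquad\liminf_k\E M^-_{K,k}\ge\mu^-(K).
\end{equation}
\end{lemma}
\begin{proof}
Let $\bar L^{(i)}$ and $L^{(i)}$ be the lengths computed in the $i$th block of $k$ steps. Then
$$\bar L_{Kk}\le M^+_{K,k}\max_{i\le K}\bar L^{(i)},\qquad L_{Kk}\ge M^-_{K,k}\min_{i\le K}L^{(i)}.$$
Put $u=C\log K\cdot\E\bar L_k$ and $v=\E L_k/(C\log K)$ with a large absolute $C$. By Lemma \ref{lem:conc},
\begin{align*}
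\E\bar L_{Kk}&\le u\,\E M^+_{K,k}+K^2\,\E[\bar L_k;\bar L_k>u]\le u\,\E M^+_{K,k}+\E\bar L_k,\\
\E L_{Kk}&\ge v\left(\E M^-_{K,k}-K^2\,\P(L_k<v)\right)\ge v\left(\E M^-_{K,k}-\tfrac12\right).
\end{align*}
This proves \eqref{eq:up} and \eqref{eq:down}. The proof of \eqref{eq:mu} is that of \eqref{eq:up}, since by scaling the count $M^+$ for $K$ blocks of $Z$ of length $k$ has the law of $M_K^+$.

Almost surely $Z$ is continuous at the integers. So by Skorokhod's theorem the $K$ ranges of the walk, divided by $a_k$, converge jointly in law to the closed ranges of $Z$ in the Hausdorff metric. In this metric $M^+$ is upper semicontinuous and $M^-$ is lower semicontinuous. Both are bounded, and \eqref{eq:semi} follows.
\end{proof}

Iterating \eqref{eq:mu} and using monotonicity, we get for every $K\ge2$
$$\limsup_n\frac{\log\mu^+(n)}{\log n}\le\frac{\log(C_2\mu^+(K)\log K)}{\log K}.$$
Taking the lower limit in $K$ shows that
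\begin{equation}\label{eq:beta}
\beta=\beta(\alpha,\rho):=\lim_{n\to\infty}\frac{\log\mu^+(n)}{\log n}
\end{equation}
exists. Put $\gamma=\max\{0,1-1/\alpha\}$, so that $\gamma\le\rho$ and $\gamma\le1/\alpha$. The next result shows that the upper and lower recursions give the same exponent.

\begin{proposition}\label{prop:match}
If $\beta>\gamma$, then $\mu^-(n)\ge n^{\beta-o(1)}$ and $\beta\le1/\alpha$.
\end{proposition}
\begin{proof}
Fix $\delta\in(0,1)$ and let $k=\lceil n^\delta\rceil$. Let $R_i$ be the closed ranges of $Z$ on unit intervals, arranged in $\lceil n/k\rceil$ groups of $k$ consecutive sets. Call $R_i$ \emph{wide} if its diameter exceeds $k^{1/\alpha}$. We claim that the following hold with probability tending to one.
\begin{enumerate}
\item $M_n^+\ge\mu^+(n)/\log^2n$.
\item The count $M^+$ of the closed ranges of $Z$ over the groups is at most $\mu^+(\lceil n/k\rceil)\log n$.
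\item $\sup_{t\le2n}|Z_t|\le n^{1/\alpha}\log n$.
\item Each group contains at most $\log^2n$ wide sets.
\item For each integer $y$, each group contains at most $k^\gamma\log^3n$ sets meeting $[y,y+1]$.
\end{enumerate}
Property (1) follows from Lemma \ref{lem:conc}, and (2) and (3) follow from scaling and Markov's inequality or the tail bound for $Z$. The number of wide sets in a group is binomial with bounded mean, which gives (4).

To prove (5), let $N_y$ be the number of $i\le k$ such that $R_i$ meets $[y,y+1]$, where $y\in\R$. Choose $B$ with $\P(\sup_{t\le1}|Z_t|\le B)\ge1/2$. If $R_i$ meets $[y,y+1]$, then $Z$ enters $(y-1,y+2)$ during $[i-1,i)$. The strong Markov property at the entrance time gives
$$\P(R_i\cap[y,y+1]\ne\emptyset)\le2\P(|Z_i-y|\le B+2)\le Ci^{-1/\alpha}.$$
Hence $\sup_y\E N_y\le Ck^\gamma\log n$. By the Markov property at the end of the interval in which the count reaches $a$, the function $a\mapsto\sup_y\P(N_y\ge a)$ is submultiplicative. Therefore $\sup_y\P(N_y\ge k^\gamma\log^3n)\le e^{-c\log^2n}$ for large $n$. A union bound over the groups and over the integers $y$ allowed by (3) proves (5).

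Assume (1)--(5), and take $z_1\le\dots\le z_m$ and $i_1<\dots<i_m$ realizing $M_n^+$. Then $m\ge n^{\beta-o(1)}$. By (2), the number $g$ of groups used is at most $n^{(1-\delta)\beta+o(1)}$. Discard the points whose sets are wide. By (4), and since $\beta>0$, at least $m/2$ points remain for large $n$.

Let $s$ be the number of distinct values of $\lfloor z_j\rfloor$ among the remaining points. Both $\lfloor z_j\rfloor$ and the index of the group are non-decreasing in $j$, so the pair formed by them takes at most $g+s$ values. By (5),
$$m/2\le(g+s)k^\gamma\log^3n.$$
Since $\beta-\delta\gamma>(1-\delta)\beta$, the term $g$ is negligible, and
$$s\ge n^{\beta-\delta\gamma-o(1)}.$$
Comparison with (3) gives $\beta-\delta\gamma\le1/\alpha$.

Now choose one remaining point for each of the $s$ values, and keep every $r$th of them, where $r=\lceil2k^{1/\alpha}\rceil+1$. Consecutive kept points differ by more than $2k^{1/\alpha}$. Their sets are not wide, so they are strictly ordered. Thus $M_n^-\ge n^{\beta-\delta\gamma-\delta/\alpha-o(1)}$ with probability tending to one. Letting $\delta\to0$ proves both claims.
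\end{proof}

\begin{theorem}\label{thm:main}
Let $S\in\D(\alpha,\rho)$, and let $\beta$ be given by \eqref{eq:beta}. Then, almost surely, each of $L_n$, $\bar L_n$, $\E L_n$ and $\E\bar L_n$ equals $n^{\beta+o(1)}$. If $\alpha\rho=1$, then $\beta=\rho$. If $\alpha\rho<1$, then $\rho<\beta\le1/\alpha$.
\end{theorem}
\begin{proof}
By Lemma \ref{lem:conc} it is enough to treat the expectations. Fix $K$. By \eqref{eq:up}, \eqref{eq:down} and \eqref{eq:semi}, for all large $k$,
$$\E\bar L_{Kk}\le2C_2\mu^+(K)\log K\cdot\E\bar L_k,\qquad\E L_{Kk}\ge\frac{\mu^-(K)}{2C_2\log K}\,\E L_k.$$
We iterate these bounds along the powers of $K$ and then let $K\to\infty$. This gives
$$\limsup_K\frac{\log\mu^-(K)}{\log K}\le\liminf_n\frac{\log\E L_n}{\log n}\le\limsup_n\frac{\log\E\bar L_n}{\log n}\le\beta.$$
If $\beta>\gamma$, the first term is at least $\beta$ by Proposition \ref{prop:match}. If $\beta\le\gamma$, the second term is at least $\rho\ge\beta$ by Corollary \ref{cor:lower}. In both cases the limits exist and equal $\beta$, and $\rho\le\beta\le1/\alpha$. This settles the case $\alpha\rho=1$.

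Let $\alpha\rho<1$. By Lemma \ref{lem:good}(a), all large levels are $\eps$-good. Since $V$ is unbounded and $V(2x)\le2V(x)$, we can choose an infinite sequence of $\eps$-good levels satisfying \eqref{eq:spaced} and $V(x_{j+1})\le2AV(x_j)$. Then $J\ge c\log V(x_J)$ for all $J$, and Corollary \ref{cor:lower} gives $\beta>\rho$.
\end{proof}

For a symmetric walk define
$$r_k=\inf\{x>0:h(x)\le1/k\},\qquad\Theta_n=\sum_{k\le n}\P(|\xi|>r_k).$$
The $k$th term is at most $1/k$. For large $k$ we have $h(r_k)=1/k$, and $r_k^2/k$ is non-decreasing.

\begin{theorem}\label{thm:sym}
Let $S$ be symmetric. If $\Theta_n=o(\log n)$, then almost surely $L_n=n^{1/2+o(1)}$ and $\bar L_n=n^{1/2+o(1)}$. Otherwise $\limsup_n\log L_n/\log n>1/2$ almost surely.
\end{theorem}
\begin{proof}
Again we work with expectations. Assume first that $\Theta_n=o(\log n)$. The lower bound is in Corollary \ref{cor:lower}. Let $\mu^+$ refer to Brownian motion, and fix $\delta>0$. Since $\beta(2,1/2)=1/2$, there is $K$ with $C_2(\mu^+(K)+1)\log K\le K^{1/2+\delta}$. We claim that for some integer $D$,
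\begin{equation}\label{eq:gauss}
k\ge D\ \text{ and }\ \Theta_k-\Theta_{\lfloor k/D\rfloor}\le1/D\quad\Longrightarrow\quad\E M^+_{K,k}\le\mu^+(K)+1.
\end{equation}
If not, take a counterexample $k=k(D)$ for each $D$ and let $D\to\infty$. Fix $B\ge1$. The terms of $\Theta_k$ with indices $i\in(k/(2B),k/B]$ have sum tending to zero, and $r_i\le r_k/\sqrt B$ for these indices. Hence $k\P(|\xi|>r_k/\sqrt B)\to0$. Together with symmetry and $kh(r_k)=1$, this implies that $S_k/r_k$ converges to the standard normal law, by the central limit theorem for triangular arrays. This contradicts \eqref{eq:semi} and proves \eqref{eq:gauss}.

Each index lies in a bounded number of the intervals $(K^j/D,K^j]$. So the hypothesis of \eqref{eq:gauss} fails for $k=K^j$ for at most $C(1+\Theta_{K^J})=o(J)$ values $j\le J$. For these values we use $\E\bar L_{Kk}\le K\E\bar L_k$. For the others \eqref{eq:up} gives $\E\bar L_{Kk}\le K^{1/2+\delta}\E\bar L_k$. Hence $\E\bar L_n\le n^{1/2+\delta+o(1)}$.

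Now assume that, for some $\delta>0$, $\Theta_n\ge3\delta\log n$ for infinitely many $n$. Let $I$ be the set of $k$ with $\P(|\xi|>r_k)\ge\delta/k$. For all large such $n$,
$$\sum_{k\in I,\ k\le n}\frac1k\ge\delta\log n.$$
For large $k\in I$ the level $x=r_k/3$ satisfies $1/k\le h(x)\le9/k$. By Lemma \ref{lem:good}(b) it is $\eps$-good with $\eps=\eps(\delta)$, and by Lemma \ref{lem:product} we have $V(x)\approx\sqrt k$.

Fix a large $B$. The sum of $1/i$ over $k\le i<Bk$ is at most $1+\log B$. Choosing greedily, we therefore find $k_1,\dots,k_J\in I\cap[B,n]$ with $k_{j+1}\ge Bk_j$ and $J\ge c\log n$. If $B$ is large enough, the levels $x_j=r_{k_j}/3$ satisfy \eqref{eq:spaced}. Since $V(x_J)\le C\sqrt n$, Corollary \ref{cor:lower} completes the proof.
\end{proof}

\section{Estimates of the exponent}

The bound $\beta\le1/\alpha$ says nothing for $\alpha\le1$. We complement it, and then give examples. As in the upper bound of \cite{PP}, we use the fact that a large descent forces a subsequence to give up one of two parts of the path.

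\begin{proposition}\label{prop:upper}
We have $\beta(\alpha,\rho)<1$. Moreover, there is an absolute constant $\kappa>0$ such that $\E\bar L_n\le n^{1-\kappa+o(1)}$ for every symmetric walk.
\end{proposition}
\begin{proof}
Suppose that, for some $m\ge3$ and $q>0$, the event
$$F_n=\Big\{\min_{0<t\le n}S_t>\max_{(m-1)n<t\le mn}S_t\Big\}$$
has probability at least $q$ for all large $n$. Take $n=Kk$. Let $\Sigma_i$ be the sum of the $K$ copies of $\bar L_k$ obtained by cutting $((i-1)n,in]$ into blocks of length $k$. On $F_n$ no non-decreasing subsequence uses both the first and the last of these $m$ intervals. Hence
$$\bar L_{mn}\le\Sigma_1+\dots+\Sigma_m-\mathbf 1_{F_n}\min\{\Sigma_1,\Sigma_m\}.$$
By Lemma \ref{lem:conc}, $\E|\Sigma_i-K\E\bar L_k|\le C\sqrt K\,\E\bar L_k$ with an absolute $C$. For $K=K(q)$ large and all large $k$ we get
$$\E\bar L_{mKk}\le(mK-qK+2C\sqrt K)\,\E\bar L_k\le(m-q/2)K\,\E\bar L_k.$$
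Iteration gives an exponent smaller than $1$ that depends only on $m$ and $q$.

For $S\in\D(\alpha,\rho)$ we can take $m=3$, by Skorokhod's theorem and because $Z_1$ is unbounded below. For a symmetric walk and large $n$, choose $x$ with $h(x)=1/(2C_1n)$. By \eqref{eq:pruitt}, $\P(\sigma_x>n)\ge1/2$ and $\E\sigma_{3x}\le18C_1^2n$. With $m=2+\lceil72C_1^2\rceil$, Markov's inequality and symmetry give $\P(S_{(m-2)n}<-3x)\ge3/16$. The event $F_n$ occurs if the walk stays within $x$ of its starting point on each of the two outer intervals and falls by more than $3x$ between them. So $q=3/64$ will do.
\end{proof}

\begin{example}
Let $\xi$ be symmetric and attracted to a stable law of index $\alpha<2$. Then
$$\tfrac12<\beta(\alpha,\tfrac12)\le\min\{1/\alpha,\ 1-\kappa\}.$$
In particular $\beta(\alpha,1/2)\to1/2$ as $\alpha\to2$.
\end{example}

\begin{example}
Let $1<\alpha<2$, $\E\xi=0$, $\P(\xi<-x)\sim cx^{-\alpha}$ and $\P(\xi>x)=o(x^{-\alpha})$. Then $\rho=1/\alpha$ and $L_n=n^{1/\alpha+o(1)}$, so the records are optimal up to a factor $n^{o(1)}$. For decreasing subsequences they are not: the exponent of $-S$ is strictly larger than $1-1/\alpha$.
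\end{example}

\begin{example}
Let $\xi$ be symmetric with $\E|\xi|^p<\infty$ for all $p<2$. Put $f_k=\E[\xi^2\wedge r_k^2]$, which equals $r_k^2/k$ for large $k$. For such $k$,
$$f_k-f_{k-1}\ge(r_k^2-r_{k-1}^2)\P(|\xi|>r_k)\ge f_k\,\P(|\xi|>r_k).$$
Hence $\Theta_n\le C+\log(r_n^2/n)$. Since $r_n\le C_pn^{1/p}$ for every $p<2$, Theorem \ref{thm:sym} gives $\bar L_n=n^{1/2+o(1)}$.
\end{example}

\begin{example}
No moment condition is necessary for the exponent $1/2$. Let $\xi$ be symmetric, and let $|\xi|$ take values $0<y_0<y_1<\cdots$ with $\P(|\xi|\ge y_j)=t_j=2^{1-2^j}$. Each non-zero term of $\Theta_n$ equals some $t_j$, and $t_j$ occurs at most $1/t_j$ times. The terms not exceeding $1/n$ add up to at most $1$. Thus $\Theta_n=O(\log\log n)$ and $\bar L_n=n^{1/2+o(1)}$, however fast the $y_j$ grow.
\end{example}

\end{document}
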